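\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\esc}{\operatorname{esc}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sR}{\mathsf{R}}

\title{Local limit theorems for the planar uniform spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
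Adding an edge to the uniform spanning tree of $\Z^2$ closes a cycle. In 1992, Manna, Dhar, and Majumdar predicted that this cycle has length $n$ with probability of order $n^{-8/5}$, and area $n$ with probability of order $n^{-11/8}$. We prove both predictions, in the form of asymptotic equalities for the individual point probabilities. The exponent $13/5$ predicted by Dhar and Dhar for erased loops follows.

We also prove a local limit theorem for the number of steps of a planar loop-erased random walk. This sharpens a weak limit theorem of Lawler and Viklund, and shows that the Minkowski content of radial $\mathrm{SLE}_2$ has a smooth density. The main ingredient is a bound for the characteristic functions of length and area which holds at all frequencies and in arbitrary domains.
\end{abstract}

\maketitle

\section{Introduction}
The uniform spanning tree $\mc{T}$ of $\Z^2$, constructed by Pemantle \cite{Pem} as a limit of random spanning trees of large boxes, is one of the basic critical models in the plane. Its paths are loop-erased random walks, and it is closely tied to the abelian sandpile.

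Let $\Gamma$ be the path in $\mc{T}$ from the origin to its neighbor $\e=(1,0)$. Together with the edge $\{0,\e\}$ it forms a cycle. We write $\sL$ for the length of this cycle and $\sA$ for the number of faces it encloses, with $\sL=2$ and $\sA=0$ if the edge already belongs to $\mc{T}$. Manna, Dhar, and Majumdar \cite{MDM} predicted that
\begin{equation}\label{eq:prediction}
\PP[\sL=n]\approx n^{-8/5},\qquad\PP[\sA=n]\approx n^{-11/8},
\end{equation}
where $n$ is even in the first case. The second exponent reappears in the work of Dhar and Manna \cite{DM} on sandpile avalanches.

These exponents are now understood at the level of tail probabilities. Kenyon \cite{Ken} proved that a loop-erased walk needs $R^{5/4+o(1)}$ steps on average to travel a distance $R$. This was refined by Masson \cite{Mas}, by Barlow and Masson \cite{BM10}, and by Lawler \cite{Law14}, and Barlow, Croydon, and Kumagai \cite{BCK} deduced that $\PP[\sL\ge n]$ has order $n^{-3/5}$. Weak limits are known as well. Lawler, Schramm, and Werner \cite{LSW} showed that the loop-erased walk converges to $\mathrm{SLE}_2$, and Lawler and Viklund \cite{LV21,LV17} showed that its rescaled length converges to a multiple of the Minkowski content of the limit. Holden and Sun \cite{HS} obtained a scaling limit for the distances in $\mc{T}$ and in its dual.

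These results describe a length of order $n$ only through intervals whose size is also of order $n$. They are consistent with, say, long cycles never having length divisible by $3$. To prove \eqref{eq:prediction} one needs a \emph{local limit theorem}, and to our knowledge none has been available for these quantities.

A standard way to make a limit theorem local is to find many independent bounded modifications of the configuration; see Penrose and Peres \cite{PP} for a general formulation. There are two obstacles here. A path of length $n$ has room for only $O(n)$ bounded modifications, and these smooth its length on the scale $\sqrt{n}$, far below the size of its fluctuations. Moreover, the weight of a loop-erased path is nonlocal, so that distant modifications are not independent. We address the first obstacle by constructing modifications on every scale, and the second by an exact expansion of their interaction.

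\subsection*{Notation}
The letters $c$ and $C$ denote positive constants that may change from line to line. We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$. Constants are absolute unless a subscript says otherwise. Distances are measured in the sup norm $\|\cdot\|$, and we put $\Lambda_r(x)=\{y\in\Z^2:\|y-x\|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. A \emph{path} is a self-avoiding nearest-neighbor walk, and $|\omega|$ is the number of steps of a walk $\omega$. We often identify a walk with its set of vertices.

\subsection{Main results}
Our first result confirms \eqref{eq:prediction}.

\begin{theorem}\label{thm:cycle}
There are constants $c_1,c_2>0$ such that, as $n\to\infty$,
\[\PP[\sL=n]=(c_1+o(1))\,n^{-8/5}\quad\text{for even }n,\qquad\PP[\sA=n]=(c_2+o(1))\,n^{-11/8}.\]
\end{theorem}

\begin{remark}
By planar duality, $\sA$ has the law of the number of vertices that are cut off from infinity when a given edge of $\Z^2$ is deleted from $\mc{T}$. Our proof gives neither the values of $c_1,c_2$ nor a rate of convergence.
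\end{remark}

Let $\hat\gamma$ be the infinite loop-erased walk from the origin. The probability that it arrives at $\e$ after $n-1$ steps is the rate at which a planar random walk erases loops of length $n$. Dhar and Dhar \cite{DD} predicted the exponent $13/5$ for this rate.

\begin{corollary}\label{cor:erased}
As $n\to\infty$ through even integers, $\PP[\hat\gamma(n-1)=\e]=(c_1+o(1))\,n^{-13/5}$.
\end{corollary}

Our second result concerns the loop-erased walk in a domain. Let $\Omega\ni0$ be a bounded simply connected domain with analytic boundary, and fix $b\in\partial\Omega$. Consider the vertices $x$ for which $x+[-\frac12,\frac12]^2\subseteq R\Omega$, and let $D_R$ be the component of the origin in this set. Choose $b_R\notin D_R$ adjacent to $D_R$ with $b_R/R\to b$. Let $\gamma_R$ be the loop-erasure of a simple random walk from $0$ that is stopped on leaving $D_R$ and conditioned to do so at $b_R$. By \cite{LV17}, $R^{-5/4}|\gamma_R|$ converges in law to a constant multiple $\mc{M}$ of the Minkowski content of radial $\mathrm{SLE}_2$ in $\Omega$ from $b$ to $0$.

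\begin{theorem}\label{thm:lerw}
The random variable $\mc{M}$ has a $C^\infty$ density $f$, and
\[\lim_{R\to\infty}\ \sup_n\bigg|\frac{R^{5/4}}{2}\,\PP\big[|\gamma_R|=n\big]-f\Big(\frac{n}{R^{5/4}}\Big)\bigg|=0,\]
where $n$ ranges over the integers with the same parity as the coordinate sum of $b_R$.
\end{theorem}

Both theorems come from one Fourier estimate. Throughout the paper, $(X,\alpha)$ denotes either of the two pairs
\[X(\omega)=\frac{|\omega|}{2},\quad\alpha=\frac54,\qquad\text{or}\qquad X(\omega)=\int_\omega y_1\,dy_2,\quad\alpha=2.\]
We call these the \emph{length} and \emph{area} cases. In both, $X$ is additive under concatenation, and its values on walks with the same endpoints differ by integers.

\begin{theorem}\label{thm:fourier}
Let $\Lambda_R\subseteq D\subsetneq\Z^2$. Let $\gamma$ be the loop-erasure of a simple random walk from $0$ that is stopped on leaving $D$ and conditioned to do so at a given point $b$. Then
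\[\big|\E e^{itX(\gamma)}\big|\le C\exp\big(-c(|t|R^\alpha)^c\big)\qquad\text{for all }|t|\le\pi.\]
\end{theorem}

\begin{remark}
Fourier inversion gives $\sup_n\PP[|\gamma|=n]\lesssim R^{-5/4}$, with no assumption on the shape of $D$. This is optimal by Theorem~\ref{thm:lerw}.
\end{remark}

\subsection{Overview of methods}
We bound the characteristic function by freezing most of the path and resampling it in many small regions. Letting these regions depend on the frequency is a technique from the work of Berkowitz \cite{Ber} and of Sah and Sawhney \cite{SS} on subgraph counts. Here the regions for the frequency $t$ have diameter about $|t|^{-1/\alpha}$. The argument has three parts.
\begin{enumerate}
\item We show that resampling one region gains a constant factor. To do so we assemble two paths which agree outside the region, one passing straight through it and one making a large detour. Their building blocks are cut out of a loop-erased walk in a disc, whose speed is controlled by the weak limit theorem.
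\item We show that the gains from different regions multiply. The regions interact only through random walk loops that reach far outside them. Expanding this interaction in a series costs a bounded factor.
\item We transfer the estimate to $\Gamma$, where it shows that the point probabilities of $\sL$ and $\sA$ vary slowly. Their averages over long intervals are functionals of the contour process of $\mc{T}$, and we show that these converge.
\end{enumerate}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the results we quote and proves some random walk estimates. Section~\ref{sec:one} treats a single region. Section~\ref{sec:lerw} decouples the regions and proves Theorems~\ref{thm:fourier} and~\ref{thm:lerw}. Section~\ref{sec:cycle} proves Theorem~\ref{thm:cycle} and Corollary~\ref{cor:erased}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Loop-erased walks and spanning trees}
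The following facts can be found in \cite[Chapter~7]{Law91} and \cite[Chapter~9]{LL}. Give a walk the weight $w(\omega)=4^{-|\omega|}$. For $D\subsetneq\Z^2$, let $G_D(x,y)$ be the total weight of the walks from $x$ to $y$ in $D$. For $y\notin D$ and $x\ne y$, let $H_D(x,y)$ be the total weight of the walks from $x$ to $y$ whose interior vertices lie in $D$. Sampling one of these walks in proportion to its weight and erasing its loops in chronological order gives the \emph{LERW from $x$ to $y$ in $D$}. Erasing loops in reverse chronological order gives the same law.

Give a rooted closed walk $\lambda$ of positive length the mass $m(\lambda)=w(\lambda)/|\lambda|$, and set
\[F_D(B)=\exp m\{\lambda\subseteq D:\lambda\cap B\ne\emptyset\}.\]
Then
\begin{equation}\label{eq:F}
F_D(B\cup B')=F_D(B)F_{D\setminus B}(B'),\qquad F_D(\{x\})=G_D(x,x)\quad(x\in D).
\end{equation}
The LERW $\gamma$ from $x$ to $y$ in $D$ equals a given admissible path $\omega$ with probability
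\begin{equation}\label{eq:law}
w(\omega)F_D(\omega)/H_D(x,y).
\end{equation}
It follows that $\gamma$ begins with a given path $\eta$, ending at $x'\ne y$, with probability
\begin{equation}\label{eq:initial}
w(\eta)F_D(\eta)H_{D\setminus\eta}(x',y)/H_D(x,y),
\end{equation}
and that on this event the rest of $\gamma$ is the LERW from $x'$ to $y$ in $D\setminus\eta$.

We also use the following properties of $\mc{T}$; see \cite{Pem,Wil,BLPS}. The edges dual to those outside $\mc{T}$ form a tree $\mc{T}^*$ on the faces, which has the same law as $\mc{T}$ up to a shift. Both trees have one end. The path $\Gamma$ is the LERW from $0$ to $\e$ in $\Z^2\setminus\{\e\}$. The ray of $\mc{T}$ from the origin is $\hat\gamma$, the local limit as $M\to\infty$ of the loop-erasure of a simple random walk stopped on leaving $\Lambda_M$. Given $\hat\gamma$, the branch of $\mc{T}$ from $\e$ to $\hat\gamma$ is the loop-erasure of a simple random walk from $\e$ stopped on $\hat\gamma$.

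\subsection{Growth estimates and scaling limits}
The first result we quote combines the estimates of Masson \cite{Mas} and of Barlow and Masson \cite{BM10} (see also \cite[Section~2]{BM11}) with the up-to-constants growth estimate of Lawler \cite{Law14}.

\begin{theorem}\label{thm:growth}
Let $R,k\ge1$ be integers, and let $M_R$ be the first time at which $\hat\gamma$ has norm $R$.
\begin{enumerate}
\item We have $\E M_R\gtrsim R^{5/4}$ and $\E M_R^k\lesssim_kR^{5k/4}$.
\item With probability $O(R^{-3/4})$, an independent simple random walk from $0$ reaches norm $R$ without visiting $\hat\gamma[0,M_R]$ at a positive time.
\item Suppose that $\Z^2\setminus D$ is infinite and connected, and that every point of $D'\subseteq D$ is within distance $R$ of $\Z^2\setminus D$. Start a simple random walk anywhere in $D$ and stop it on leaving $D$. The number of vertices of its loop-erasure in $D'$ has $k$th moment $O_k(R^{5k/4})$.
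\end{enumerate}
\end{theorem}

\begin{theorem}[Lawler and Viklund \cite{LV17}]\label{thm:LV}
There is a constant $c_*>0$ with the following property. In the setting of Theorem~\ref{thm:lerw}, the curves $u\mapsto R^{-1}\gamma_R(c_*R^{5/4}u)$ converge in law to the time reversal of radial $\mathrm{SLE}_2$ from $b$ to $0$, parametrized by its $5/4$-dimensional Minkowski content. The topology is that of convergence of durations together with uniform convergence.
\end{theorem}

The last result concerns the contour of $\mc{T}$. A \emph{corner} is a pair $(v,f)$ consisting of a vertex and an incident face. Let $e$ be the first edge met when turning counterclockwise about $v$ from $f$. If $e\in\mc{T}$, the successor of $(v,f)$ is $(v',f)$, where $v'$ is the other endpoint of $e$. Otherwise it is $(v,f')$, where $f'$ is the face across $e$. This arranges all corners in a single sequence $(v_k,f_k)_{k\in\Z}$, which we index so that $(v_0,f_0)=(0,[0,1]^2)$.

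Put $Z_0=0$. Let $Z_{k+1}-Z_k$ be $1$, $-1$, or $0$ according as the move from $v_k$ to $v_{k+1}$ goes away from the end of $\mc{T}$, goes toward it, or is trivial. Define $Z^*$ in the same way from $(f_k)$ and $\mc{T}^*$, and interpolate both linearly.

\begin{theorem}[Holden and Sun \cite{HS}]\label{thm:HS}
As the real parameter $n$ tends to infinity, the process $u\mapsto n^{-5/8}(Z_{nu},Z^*_{nu})$ converges in law, uniformly on compact sets, to a continuous process.
\end{theorem}

\subsection{Estimates for random walks}
We use the discrete Harnack inequality and the standard estimates for the Green function of a square \cite[Chapter~6]{LL} without further reference.

\begin{lemma}\label{lem:return}
Let $1\le r\le r'$, and suppose that $K$ contains a path from $\Lambda_r(x)$ to a vertex at distance at least $r'$ from $x$. A simple random walk started at distance at least $r'$ from $x$ reaches $\Lambda_r(x)$ without first visiting $K$ with probability $O((r/r')^c)$.
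\end{lemma}
\begin{proof}
The walk must cross $\log_2(r'/r)-O(1)$ disjoint dyadic annuli around $x$. From the middle of each annulus it has probability at least $c$ of making a circuit around $x$ inside that annulus. Any such circuit meets $K$.
\end{proof}

For an integer $s\ge1$, run a simple random walk from $x$ until it is first at distance $s$ from $x$. Let $\esc_s(x,K)$ be the probability that none of its interior vertices lies in $K$. The next lemma is a version for squares of a separation lemma of Masson \cite{Mas}.

\begin{lemma}\label{lem:side}
Suppose that $K\cap\Lambda_s(x)\subseteq\{y:y_1\le x_1\}$. Then, with probability at least $\esc_s(x,K)/4$, the stopped walk has no interior vertex in $K$ and ends on the right side of $\Lambda_s(x)$.
\end{lemma}
\begin{proof}
Take $x=0$, and let $g(y)$ be the probability that a walk from $y$ first reaches norm $s$ on the right side. We claim that $g(y)\le g(0)=1/4$ when $y_1\le0$. Run the walk in continuous time, so that its coordinates are independent. The first coordinate must pass through $0$ before it reaches $s$, so starting it at $0$ can only help. The time at which the second coordinate reaches $\pm s$ is stochastically largest when it starts at $0$, since it must then pass through $\pm y_2$. This proves the claim.

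Let $p$ be the probability in the lemma. The strong Markov property at the first interior visit to $K$ gives $1/4\le p+(1-\esc_s(x,K))/4$.
\end{proof}

\begin{definition}
An \emph{$R$-stem} is a path $\eta$ from the origin whose last vertex $x$, called its \emph{tip}, has larger norm than all its other vertices and satisfies $R/4\le\|x\|\le R/2$. When discussing a single stem we rotate the lattice so that $x_1=\|x\|$. Then $\eta\subseteq\{y:y_1\le x_1\}$.
\end{definition}

The second part of the following lemma says that it costs only a constant factor to keep the future of the path away from the tip. Its proof uses a reflection argument of the kind found in \cite{BM10}.

\begin{lemma}\label{lem:escape}
There is a constant $c_0\in(0,1/24)$ such that the following holds. Let $\Lambda_R\subseteq D$ and $b\notin D$, and let $\eta$ be an $R$-stem with tip $x$. Put $h^*=\max_{z\in\Lambda_{3R/4}\setminus\eta}H_{D\setminus\eta}(z,b)$.
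\begin{enumerate}
\item If $1\le s\le R/8$, then $H_{D\setminus\eta}(x,b)\gtrsim(s/R)^C\esc_s(x,\eta)\,h^*$.
\item If $1\le r\le c_0R$ and $\eta'=\eta\cup\Lambda_r(x)$, then $H_{D\setminus\eta}(x,b)\lesssim\esc_r(x,\eta)\,H_{D\setminus\eta'}(x+2r\e,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h=H_{D\setminus\eta}(\cdot,b)$ off $\eta$ and $h=0$ on $\eta$. Put $a=\lfloor R/8\rfloor$ and $\Sigma=\{z:\|x\|+a\le\|z\|\le3R/4\}$. By the maximum principle, $h^*=h(z^*)$ for some $z^*\in\Sigma$. By the Harnack inequality, $h\gtrsim h^*$ on $\Sigma$. Each point on the right side of $\Lambda_s(x)$ is joined to $\Sigma$ by a Harnack chain of $O(\log(R/s))$ squares in $\{y_1>x_1\}$. Together with Lemma~\ref{lem:side}, this proves (1).

For (2), define $h'$ from $\eta'$ as $h$ was defined from $\eta$. Lemma~\ref{lem:return} gives $h(z^*)-h'(z^*)\le h^*/2$ if $c_0$ is small. Hence $h'\gtrsim h^*$ on $\Sigma$, which contains the right side of $\Lambda_a(x)$.

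Let $g(z)$ be the probability that a walk from $z\in\Lambda_a(x)$, stopped at distance $a$ from $x$, avoids $\eta$ and ends on this side. Define $g'$ likewise from $\eta'$, and put $g^*=\max_{\Lambda_r(x)}g$. Then $h'\gtrsim g'h^*$, and by Lemma~\ref{lem:side},
\[H_{D\setminus\eta}(x,b)\le\esc_a(x,\eta)\,h^*\le4\esc_r(x,\eta)\,g^*h^*.\]
It remains to show that $g'(x+2r\e)\gtrsim g^*$.

Let $J$ be a large integer, take $c_0$ small in terms of $J$, and put $y=x+2Jr\e$. Reflection in the vertical line through $x+Jr\e$ takes $z\in\Lambda_r(x)$ to a point $\bar z\in\Lambda_r(y)$. Couple walks from $z$ and $\bar z$ by reflection until they meet on this line. Before they meet, the second walk cannot visit $\eta$, and the two have the same second coordinate. So if the first walk succeeds, then so does the second. Thus $g(z)\le g(\bar z)$, and the Harnack inequality gives $g(y)\ge cg^*$ with $c$ independent of $J$. By Lemma~\ref{lem:return} we also have $g(y)-g'(y)\lesssim J^{-c}g^*$. For a large fixed $J$ we therefore have $g'(y)\gtrsim g^*$. A Harnack chain from $y$ to $x+2r\e$ completes the proof.
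\end{proof}

\section{Bounds for conditional characteristic functions}\label{sec:one}
\subsection{Setup}
In this section $\gamma$ is as in Theorem~\ref{thm:fourier}, conditioned to begin with an $R$-stem $\eta$ with tip $x$. The \emph{half-square of radius $r$} at $x$ is
\[U=\{y\in\Lambda_r(x):y_1>x_1\}.\]
The \emph{trace of a path off $U$} is the ordered list of its maximal subpaths that avoid $U$.

\begin{proposition}\label{prop:one}
For each $t$ with $0<|t|\le\pi$ there is an integer $1\le r\lesssim|t|^{-1/\alpha}$ such that the following holds whenever $r\le c_0R$. If $\mc{G}$ is the trace of $\gamma$ off the half-square of radius $r$ at $x$, then
\[\E\,\big|\E[e^{itX(\gamma)}\mid\mc{G}]\big|\le1-c.\]
\end{proposition}

We will construct a coupled pair of paths $\gamma^0,\gamma^1$ with the same trace, such that the law of $\gamma$ is at least $c'$ times the law of each. The law of $\gamma$ is then $c'$ times the average of these two laws, plus a nonnegative measure. Writing $\Delta=X(\gamma^1)-X(\gamma^0)$, we obtain
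\begin{equation}\label{eq:switch}
\E\,\big|\E[e^{itX(\gamma)}\mid\mc{G}]\big|\le1-c'+c'\,\E|\cos(t\Delta/2)|.
\end{equation}
Note that $\Delta$ is unchanged by rotations and translations of the lattice.

\subsection{Crossings}
An \emph{$s$-crossing} is a path $\xi$ in $[-2s,2s]\times[-8s,8s]$ whose first vertex $u$ has $u_1=-2s$, whose last vertex $v$ has $v_1=2s$, and whose other vertices lie strictly between these two lines. We give it the weight
\[\nu_s(\xi)=w(\xi)\,F_{\Lambda_{40s}}(\xi)\,\esc_s(u,\xi)\,\esc_s(v,\xi).\]

\begin{lemma}\label{lem:crossing}
There is $\delta>0$ such that, for every large integer $s$, some probability measure $\bar\nu_s\lesssim\nu_s$ is supported on the $s$-crossings with at least $\delta s^{5/4}$ steps.
\end{lemma}
\begin{proof}
Let $\gamma'$ be the walk of Theorem~\ref{thm:LV} for the unit disc at scale $32s$. Call its domain $D'$ and its endpoint $b'$, so that $\Lambda_{16s}\subseteq D'\subseteq\Lambda_{32s}$. The limit curve is continuous. Hence for some $\delta>0$ and all large $s$, with probability at least $1/2$ every subpath of $\gamma'$ of diameter at least $4s$ has at least $\delta s^{5/4}$ steps.

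After a rotation, with probability at least $1/8$ this holds and $\gamma'$ first reaches norm $8s$ on the line $y_1=8s$. On this event let $\xi$ be the subpath that ends at that time and starts at the last previous visit to the line $y_1=4s$. Then $\xi-6s\e$ is an $s$-crossing, and we take $\bar\nu_s$ to be its conditional law.

Fix a possible value of $\xi$, with endpoints $u$ and $v$. We have $F_{D'\setminus\xi}(B\cup B')\le F_{D'\setminus\xi}(B)F_{D'\setminus\xi}(B')$ for all $B,B'$. So \eqref{eq:F} and \eqref{eq:law} show that $\gamma'$ traverses $\xi$ with probability at most
\[w(\xi)F_{D'}(\xi)\,H_{D'\setminus\xi}(0,u)\,H_{D'\setminus\xi}(v,b')/H_{D'}(0,b').\]
By the Harnack inequality, $H_{D'\setminus\xi}(v,b')\lesssim\esc_s(v,\xi)H_{D'}(0,b')$. By reversing walks,
\[H_{D'\setminus\xi}(0,u)\le\esc_s(u,\xi)\max_{\|z\|\ge3s}G_{D'}(0,z)\lesssim\esc_s(u,\xi).\]
Since $D'-6s\e\subseteq\Lambda_{40s}$, we get $\bar\nu_s\lesssim\nu_s$.
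\end{proof}

\subsection{Bounds for $|t|\le t_0$}
Here $t_0>0$ is a small constant that will be fixed at the end of this subsection. Let $s$ be large, let $J\ge16$ be an integer, and put $S=Js$ and $r=300S$. Assume that $r\le c_0R$. Translate the coordinates so that the tip is $x=(-200S,0)$.

Sample three independent crossings. Two of them, $\xi_-$ and $\xi_+$, have law $\bar\nu_s$ and are translated by $(-50s,0)$ and $(50s,0)$. The third, $\zeta$, has law $\bar\nu_S$ and is translated by $(0,50S)$. The corresponding translates of $\Lambda_{40s}$, $\Lambda_{40s}$, and $\Lambda_{40S}$ are disjoint subsets of $U$. Define the \emph{corridors}
\begin{align*}
E_{\mathrm{in}}&=[-200S-s,-51s]\times[-10s,10s],\\
E_0&=[-49s,49s]\times[-10s,10s],\\
E_{\mathrm{out}}&=\big([51s,100S]\times[-10s,10s]\big)\cup\big(D\setminus\Lambda_r(x)\big),\\
E_-&=\big([-49s,-s]\times[-10s,30s]\big)\cup\big([-10S,-s]\times[20s,30s]\big)\cup\big([-10S,-S]\times[20s,60S]\big),
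\end{align*}
and let $E_+$ be the mirror image of $E_-$ in the line $y_1=0$. Thus $E_{\mathrm{in}},E_0,E_{\mathrm{out}}$ run along the horizontal axis, while $E_-$ climbs from $\xi_-$ to $\zeta$ and $E_+$ descends from $\zeta$ to $\xi_+$.

For each corridor $E$, let $E'$ be what remains after deleting $\eta$ and the three crossings. Form the concatenations
\[\gamma^0=\eta\,\sigma_{\mathrm{in}}\,\xi_-\,\sigma_0\,\xi_+\,\sigma_{\mathrm{out}},\qquad\gamma^1=\eta\,\sigma_{\mathrm{in}}\,\xi_-\,\sigma_-\,\zeta\,\sigma_+\,\xi_+\,\sigma_{\mathrm{out}}.\]
Given the crossings, the \emph{connectors} $\sigma_\bullet$ are independent LERWs in the sets $E'_\bullet$ between the required endpoints, with $\sigma_{\mathrm{out}}$ ending at $b$. The corridors used by either concatenation are disjoint, so both are paths. They have the same trace off $U$.

\begin{lemma}\label{lem:glue}
The law of $\gamma$ is at least $c_J$ times the law of $\gamma^0$, and at least $c_J$ times the law of $\gamma^1$.
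\end{lemma}
\begin{proof}
Constants in this proof may depend on $J$. If $u$ is an endpoint of a crossing, write $\esc(u)$ for the corresponding factor in $\nu_s$ or $\nu_S$. Write $\esc(x)=\esc_s(x,\eta)$.

Consider a connector from $v$ to $u$ other than $\sigma_{\mathrm{out}}$. Its corridor $E$ contains the two squares that define $\esc(v)$ and $\esc(u)$. In each square the obstacle lies in a half-plane, so Lemma~\ref{lem:side} applies to the side facing away from it. These two sides are joined in $E'$ by a bounded chain of squares of side comparable to $s$. Hence $G_{E'}\gtrsim1$ between any point of the one and any point of the other. Splitting a walk when it first reaches the boundary of the first square, and when it last leaves the boundary of the second, gives
\[H_{E'}(v,u)\gtrsim\esc(v)\esc(u).\]
Now let $v$ be the start of $\sigma_{\mathrm{out}}$. Lemma~\ref{lem:side}, a Harnack chain along the horizontal axis, and Lemma~\ref{lem:escape}(2) give
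\[H_{E'_{\mathrm{out}}}(v,b)\gtrsim\esc(v)\,H_{D\setminus(\eta\cup\Lambda_r(x))}(x+2r\e,b)\gtrsim\esc(v)\,H_{D\setminus\eta}(x,b)/\esc(x).\]

Let $\omega$ be a possible value of the part of $\gamma^0$ or $\gamma^1$ after $\eta$. For each crossing in $\omega$, consider the loops which meet it and stay in its translate of $\Lambda_{40s}$ or $\Lambda_{40S}$. For each connector, consider the loops which meet it and stay in its set $E'$. These families are disjoint, and all their members are counted in $F_{D\setminus\eta}(\omega)$. By \eqref{eq:law} and the two bounds above,
\[\frac{w(\omega)F_{D\setminus\eta}(\omega)}{H_{D\setminus\eta}(x,b)}\gtrsim\prod_{\text{crossings }\xi}\nu(\xi)\prod_{\text{connectors }\sigma}P(\sigma),\]
where $\nu$ is $\nu_s$ or $\nu_S$ as appropriate and $P(\sigma)$ is the conditional probability of the connector. By Lemma~\ref{lem:crossing}, the right side is at least a constant times the probability of sampling these pieces.

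Finally, $\omega$ determines its pieces. Indeed, each crossing meets the vertical midline of its rectangle, and no other piece does. The crossing is recovered by following $\omega$ in both directions from this midline until it reaches the two vertical sides.
\end{proof}

\begin{lemma}\label{lem:gap}
There is a choice of $J$ such that, for all large $s$, we have $cs^\alpha\le|\Delta|\le Cs^\alpha$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
We begin with the length case. The law of $\sigma_0$ does not depend on $J$, $D$, $b$, or $\eta$. Apply Lemma~\ref{lem:glue} with $J=16$, $R=\lceil r/c_0\rceil$, and $D=\Lambda_R$. Average over the exit point $b$ and over the stem ending at norm $\lceil R/4\rceil$. Theorem~\ref{thm:growth}(3) then gives $\E|\sigma_0|\le Bs^{5/4}$ for an absolute constant $B$.

Now fix $J\ge16$ with $\delta J^{5/4}\ge8B$. The same argument gives $\E|\sigma_-\zeta\sigma_+|\le B's^{5/4}$ for a constant $B'$. We always have $|\zeta|\ge8Bs^{5/4}$. By Markov's inequality, $2Bs^{5/4}\le\Delta\le2B's^{5/4}$ with probability at least $1/2$.

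For the area case, take the part of $\gamma^i$ from the start of $\xi_-$ to the end of $\xi_+$. Close it up by stepping right, going down to height $-10s-1$, left to the line $y_1=-52s-1$, up, and one step right. This gives two simple closed curves, and $\Delta$ is the difference of their signed areas. For $i=0$ the area is at most $2300s^2$. For $i=1$ it is $O(S^2)$, and the curve encloses $(-S,S)\times(30s,42S)$. To see this, note that an upward ray from a generic point of that rectangle meets only $\zeta$, and does so an odd number of times. The rectangle has area at least $80S^2$, so $S^2\le|\Delta|\lesssim S^2$.
\end{proof}

With $C$ as in Lemma~\ref{lem:gap}, take $s=\lfloor(C|t|)^{-1/\alpha}\rfloor$. Choose $t_0$ so that $s$ is large enough whenever $|t|\le t_0$. Then $c\le|t\Delta|\le1$ with probability at least $1/2$, and \eqref{eq:switch} proves Proposition~\ref{prop:one} in this range.

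\subsection{Bounds for $t_0<|t|\le\pi$}
Take $r=3$. Let $\gamma^0$ continue $\eta$ by three steps to the right. Let $\gamma^1$ continue it by the steps right, up, right, down, right. Complete both with the same LERW from $x+3\e$ to $b$ in $D\setminus\eta'$, where $\eta'=\eta\cup\Lambda_3(x)$. By Lemma~\ref{lem:escape}(2),
\[H_{D\setminus\eta'}(x+3\e,b)\ge4^{-3}H_{D\setminus\eta'}(x+6\e,b)\gtrsim H_{D\setminus\eta}(x,b).\]
By \eqref{eq:law}, the law of $\gamma$ is therefore at least a constant times the law of each $\gamma^i$. In both cases $|\Delta|=1$, so \eqref{eq:switch} completes the proof of Proposition~\ref{prop:one}.\qed

\section{Local limit theorem for loop-erased random walk}\label{sec:lerw}
\subsection{Setup}
Fix $t\ne0$, let $r$ be given by Proposition~\ref{prop:one}, and put $q=R/r$. Since $|t|R^\alpha\lesssim q^\alpha$, we may assume that $q$ is large. In this section $o(1)$ refers to the limit $q\to\infty$. For a small constant $\kappa\le1/8$, set
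\[N=\lfloor q^\kappa\rfloor,\qquad\ell=\lfloor R/(8N)\rfloor,\qquad r'=\lfloor\sqrt{rR}\rfloor,\qquad\rho_j=\lceil R/4\rceil+j\ell\quad(1\le j\le N+1).\]

Let $\gamma$ be the LERW from $0$ to $b$ in $D$. Until Lemma~\ref{lem:product} we allow two settings. The first is that of Theorem~\ref{thm:fourier}. In the second, $\gamma=\Gamma$, so that $b=\e$ and $D=\Z^2\setminus\{\e\}$, and we work on the event that $\Gamma$ leaves $\Lambda_R$.

Let $T_j$ be the first time at which $\gamma$ has norm $\rho_j$. Write $\eta_j=\gamma[0,T_j]$, which is an $R$-stem, and let $x_j$ be its tip. For $j\le N$, let $U_j$ be the half-square of radius $r$ at $x_j$ and let $V_j=\Lambda_{r'}(x_j)$. The tips are at mutual distance at least $\ell$, and both $r/r'$ and $r'/\ell$ are $O(q^{-3/8})$. Lemma~\ref{lem:return} therefore provides $\eps=q^{-c}$, with $c$ independent of $\kappa$, such that the following hold for a simple random walk.
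\begin{enumerate}
\item[(a)] Started outside $V_j$, it reaches $U_j$ before $\eta_j\cap V_j$ with probability at most $\eps$.
\item[(b)] Started at distance at least $\ell/2$ from $x_j$, it reaches $V_j$ before $\eta_j$ with probability at most $\eps$.
\end{enumerate}
We choose $\kappa$ so small that $N^C\eps=o(1)$ for each of the finitely many exponents $C$ that occur below.

\subsection{Decoupling}
Let $\mc{O}$ record the tips and the trace of $\gamma$ off $\bigcup_jU_j$, and let $K$ be the vertex set of this trace. Each gap in the trace is filled by a path whose interior lies in a single $U_j$. Let $\Theta_j$ be the set of ways to fill the gaps belonging to $U_j$ by paths with nonempty disjoint interiors in $U_j$.

No vertex of any $U_j$ has norm $\rho_i$ for any $i$, so changing the fillings does not move the tips. Thus the paths compatible with $\mc{O}$ correspond to the points $(\theta_j)$ of $\prod_j\Theta_j$. By \eqref{eq:F} and \eqref{eq:law}, their conditional probabilities are proportional to $F_{D\setminus K}(\bigcup_j\theta_j)\prod_jw(\theta_j)$. Also, $X(\gamma)-\sum_jX(\theta_j)$ is determined by $\mc{O}$.

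Let $\mu_j$ be the probability measure on $\Theta_j$ proportional to $w(\theta)F_{V_j\setminus K}(\theta)$, and put
\[\varphi_j=\sum_{\theta\in\Theta_j}\mu_j(\theta)e^{itX(\theta)}.\]

\begin{lemma}\label{lem:decouple}
We have
\[\big|\E[e^{itX(\gamma)}\mid\mc{O}]\big|\le2\prod_{j=1}^N\max\big(|\varphi_j|,\tfrac12\big).\]
Moreover, if $\mc{G}_j$ is the trace of $\gamma$ off $U_j$, then $\big|\E[e^{itX(\gamma)}\mid\mc{G}_j]\big|=|\varphi_j|+o(1)$.
\end{lemma}
\begin{proof}
Write $U=\bigcup_jU_j$ and $V=\bigcup_jV_j$. Let $\mc{L}$ be the set of loops in $D\setminus K$ which meet $U$ and are not contained in $V$. Let $k(\lambda)$ be the number of half-squares met by $\lambda$. We first show that
\begin{equation}\label{eq:loops}
\sum_{\lambda\in\mc{L}}m(\lambda)2^{k(\lambda)}=o(1).
\end{equation}

For $y,y'\in U$, let $Q(y,y')$ be the total weight of the walks in $D\setminus K$ which start at $y$, leave $V$, and stop at their next visit to $U$, which is at $y'$. If $y\in U_i$, the Harnack inequality bounds the exit distribution of $V_i$ from $y$ by a constant times that from $x_i$. Since $\eta_j\cap V_j\subseteq K$, property (a) gives
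\[\sum_{y'\in U}\max_{y\in U}Q(y,y')\lesssim N^2\eps.\]
A loop in $\mc{L}$ splits cyclically into some number $n\ge k(\lambda)$ of such walks. After rerooting at the start of one of them, the total mass of the loops with a given $n$ is $\operatorname{tr}(Q^n)/n\le(CN^2\eps)^n$. This proves \eqref{eq:loops}.

Next, the conditional law of $(\theta_j)$ is $\mu=\prod_j\mu_j$ reweighted by
\[I=\exp m\Big\{\lambda\in\mc{L}:\lambda\text{ meets }\bigcup_j\theta_j\Big\}=\sum_{n\ge0}\frac1{n!}\sum_{\lambda_1,\ldots,\lambda_n\in\mc{L}}\ \prod_{i=1}^nm(\lambda_i)\,\mathbf{1}\Big[\lambda_i\text{ meets }\bigcup_j\theta_j\Big].\]
By \eqref{eq:loops} we have $1\le I\le1+o(1)$. This gives the second assertion, since conditioning on $\mc{G}_j$ amounts to fixing $\mc{O}$ and all $\theta_i$ with $i\ne j$.

For the first assertion, note that each term of the series depends only on those $\theta_j$ for which $U_j$ is met by some $\lambda_i$. There are at most $\sum_ik(\lambda_i)$ such indices. Integrating out each of the other variables produces a factor $\varphi_j$. Therefore
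\[\big|\E_\mu\big[Ie^{it\sum_jX(\theta_j)}\big]\big|\le\exp\Big(\sum_{\lambda\in\mc{L}}m(\lambda)2^{k(\lambda)}\Big)\prod_{j=1}^N\max\big(|\varphi_j|,\tfrac12\big).\]
Dividing by $\E_\mu I\ge1$ completes the proof.
\end{proof}

\subsection{Controlling returns}
We would like to bound the factors in Lemma~\ref{lem:decouple} one after another. However, $\varphi_j$ is not determined by $\eta_{j+1}$, since the path may later return to $V_j$.

Let $\widetilde\varphi_j$ be defined like $\varphi_j$, but from the path $\eta_{j+1}$ in place of $\gamma$. Then $\widetilde\varphi_j=\varphi_j$ unless $\gamma$ visits $V_j$ after time $T_{j+1}$. Put $a_j=\max(|\widetilde\varphi_j|,\frac12)$. For $2\le i\le N+1$, let $Y_i$ be the number of $j<i$ such that $\gamma$ visits $V_j$ during $[T_i,T_{i+1}]$, where $T_{N+2}=|\gamma|$. Lemma~\ref{lem:decouple} gives
\begin{equation}\label{eq:Pi}
\big|\E[e^{itX(\gamma)}\mid\mc{O}]\big|\le2^{1+Y_{N+1}}\,\Pi,\qquad\text{where}\quad\Pi=2^{Y_2+\cdots+Y_N}a_1\cdots a_N.
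\end{equation}
Here $\Pi$ is a function of $\eta_{N+1}$ which does not depend on $D$ or $b$.

Put $\ell'=\lfloor\ell/4\rfloor$. For $k\ge0$, consider the walks counted by $H_{D\setminus\eta_i}(x_i,b)$ which visit at least $k$ of the squares $V_1,\ldots,V_{i-1}$. Such a walk first reaches distance $\ell'$ from $x_i$. By (b), each visit to a new square then costs a factor $N\eps$. So the total weight of these walks is at most
\begin{equation}\label{eq:visits}
\esc_{\ell'}(x_i,\eta_i)\,(N\eps)^k\max\big\{H_{D\setminus\eta_i}(z,b):z\notin\eta_i,\ R/4\le\|z\|\le3R/4\big\}.
\end{equation}

\begin{lemma}\label{lem:product}
In the setting of Theorem~\ref{thm:fourier}, we have $\E[2^{Y_{N+1}}\Pi\mid\eta_1]\lesssim e^{-cN}$.
\end{lemma}
\begin{proof}
A loop-erasure is contained in the walk that it comes from. So \eqref{eq:visits} and Lemma~\ref{lem:escape}(1) show that, given $\eta_i$, the rest of $\gamma$ visits at least $k$ of $V_1,\ldots,V_{i-1}$ with probability $O(N^C(N\eps)^k)$. In particular,
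\[\E[4^{Y_i}\mid\eta_i]\le1+1/N,\qquad\PP[\widetilde\varphi_j\ne\varphi_j\mid\eta_{j+1}]=o(1).\]
By Proposition~\ref{prop:one} and the second assertion of Lemma~\ref{lem:decouple}, we have $\E[|\varphi_j|\mid\eta_j]\le1-c$. Hence $\E[a_j^2\mid\eta_j]\le1-c$ for a smaller $c$.

Both $a_j$ and $Y_j$ are determined by $\eta_{j+1}$ when $j\le N$. Conditioning successively gives
\[\E[4^{Y_2+\cdots+Y_{N+1}}\mid\eta_1]\lesssim1,\qquad\E[a_1^2\cdots a_N^2\mid\eta_1]\le(1-c)^N.\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Completing the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
By \eqref{eq:Pi} and Lemma~\ref{lem:product}, $|\E e^{itX(\gamma)}|\lesssim e^{-cN}$. Finally, $N\gtrsim(|t|R^\alpha)^{\kappa/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lerw}]
Let $\phi_R$ and $\phi$ be the characteristic functions of $R^{-5/4}|\gamma_R|$ and $\mc{M}$. Then $\phi_R\to\phi$ pointwise by Theorem~\ref{thm:LV}. Since $D_R\supseteq\Lambda_{c_\Omega R}$, Theorem~\ref{thm:fourier} gives $|\phi_R(u)|\lesssim\exp(-c_\Omega|u|^c)$ for $|u|\le\pi R^{5/4}/2$. The same bound holds for $\phi$ on the whole line, so $\mc{M}$ has a $C^\infty$ density. For $n$ of the correct parity,
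\[\frac{R^{5/4}}2\,\PP\big[|\gamma_R|=n\big]=\frac1{2\pi}\int_{|u|\le\pi R^{5/4}/2}e^{-iunR^{-5/4}}\phi_R(u)\,du.\]
By dominated convergence, this differs from $f(nR^{-5/4})$ by a quantity that tends to zero uniformly in $n$.
\end{proof}

\section{Local limit theorems for the cycle}\label{sec:cycle}
Let $\sR$ be the largest norm of a vertex of $\Gamma$, so that $\sA\le4\sR^2$. We treat each dyadic range of $\sR$ separately. These events are rare, so every estimate must retain a factor of the order of their probability.

\subsection{Moment bounds}
\begin{lemma}\label{lem:moments}
For $R\ge1$ and integers $k\ge1$, we have $\PP[\sR>R]\lesssim R^{-3/4}$ and $\E[\sL^k;\sR\le R]\lesssim_kR^{5k/4-3/4}$.
\end{lemma}
\begin{proof}
The path $\Gamma$ consists of the rays from $0$ and from $\e$, each stopped where they merge. By symmetry it suffices to treat the second piece. Given $\hat\gamma$, this has the law of the reverse loop-erasure of a walk $\omega$ from $\e$ stopped on $\hat\gamma$. By Theorem~\ref{thm:growth}(2), $\omega$ reaches norm $\rho$ with probability $O(\rho^{-3/4})$. This proves the first bound.

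When $\omega$ does reach norm $\rho$, let $\omega'$ be its part after the first such time. Reverse erasure processes $\omega'$ first, and the remaining steps add only vertices of $\Lambda_\rho$. So every surviving vertex outside $\Lambda_\rho$ lies on the reverse loop-erasure of $\omega'$. Apply Theorem~\ref{thm:growth}(3) to $\omega'$ in $\Z^2\setminus\hat\gamma$. It shows that the number of vertices of the second piece in $\Lambda_{2\rho}\setminus\Lambda_\rho$ has $k$th moment $O_k(\rho^{5k/4-3/4})$. Summing over dyadic $\rho\le R$ by Minkowski's inequality proves the second bound.
\end{proof}

\subsection{Bounds for the characteristic function}
\begin{lemma}\label{lem:cycle-fourier}
For $R\ge1$ and $|t|\le\pi$,
\[\big|\E[e^{itX(\Gamma)};R<\sR\le2R]\big|\lesssim R^{-3/4}\exp\big(-c(|t|R^\alpha)^c\big).\]
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{sec:lerw} with $D=\Z^2\setminus\{\e\}$, for which $H_D(0,\e)=1$. By Lemma~\ref{lem:moments} we may assume that $q$ is large. The event $R<\sR\le2R$ is determined by $\mc{O}$. So by \eqref{eq:Pi}, it suffices to show that
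\begin{equation}\label{eq:goal}
\E[2^{Y_{N+1}}\Pi;\sR>R]\lesssim R^{-3/4}N^Ce^{-cN}.
\end{equation}
Let $\eta$ be a possible value of $\eta_{N+1}$, with tip $x$; in particular, $\e\notin\eta$. We need two estimates.

First, let $R/4\le\|z\|\le3R/4$ with $z\notin\eta$, and put $a=\lfloor R/8\rfloor$. Reversing walks gives
\begin{equation}\label{eq:home}
H_{D\setminus\eta}(z,\e)\le\esc_a(\e,\eta)\max_{\|y-\e\|=a}G_{D\setminus\eta}(y,z)\lesssim\esc_a(\e,\eta_1).
\end{equation}
To justify the bound on the Green function, note that a walk entering $\Lambda_{R/40}(z)$ makes $O(1)$ visits to $z$ in expectation before it leaves $\Lambda_{R/20}(z)$. Before entering again, it has probability at least $c$ of making a circuit around the origin in $\Lambda_{R/8}\setminus\Lambda_{R/16}$, and hence of meeting $\eta$.

Second, we claim that
\begin{equation}\label{eq:compare}
w(\eta)F_D(\eta)\esc_{\ell'}(x,\eta)\lesssim N^C\,\PP[\hat\gamma\text{ begins with }\eta].
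\end{equation}
Let $M$ be large. Since $\e$ has a neighbor in $\eta$, we have $G_{\Lambda_M\setminus\eta}(\e,\e)\le4$. Applying \eqref{eq:F} to $\eta\cup\{\e\}$ in both orders gives
\[F_{\Lambda_M}(\eta)=F_{\Lambda_M\setminus\{\e\}}(\eta)\,\frac{G_{\Lambda_M}(\e,\e)}{G_{\Lambda_M\setminus\eta}(\e,\e)}\gtrsim F_{\Lambda_M\setminus\{\e\}}(\eta)\log M.\]
A walk started at norm $\lfloor3R/4\rfloor$ leaves $\Lambda_M$ before entering $\Lambda_{R/2}$ with probability $\gtrsim1/\log M$. Summing Lemma~\ref{lem:escape}(1) over the exit points therefore gives
\[\sum_bH_{\Lambda_M\setminus\eta}(x,b)\gtrsim N^{-C}\esc_{\ell'}(x,\eta)/\log M.\]
Multiply the last two bounds, use \eqref{eq:initial}, and let $M\to\infty$. This proves \eqref{eq:compare}.

Now \eqref{eq:initial}, \eqref{eq:visits}, and \eqref{eq:home} bound the left side of \eqref{eq:goal} by a constant times
\[\sum_\eta w(\eta)F_D(\eta)\esc_{\ell'}(x,\eta)\,\Pi(\eta)\esc_a(\e,\eta_1)\sum_{k\ge0}(2N\eps)^k.\]
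By \eqref{eq:compare}, this is $O(N^C)$ times the expectation of $\Pi\cdot\esc_a(\e,\eta_1)\mathbf{1}[\e\notin\eta_1]$ for the path $\hat\gamma$. Lemma~\ref{lem:product} is uniform in $D$ and $b$, so in the limit it gives $\E[\Pi\mid\eta_1]\lesssim e^{-cN}$ for $\hat\gamma$. Theorem~\ref{thm:growth}(2) bounds the expectation of the other factor by $O(R^{-3/4})$. This proves \eqref{eq:goal}.
\end{proof}

Put $W=\sL/2=X(\Gamma)+1/2$ in the length case and $W=X(\Gamma)$ in the area case, so that $W$ is an integer. In the area case $|W|=\sA$, and $W$ is symmetric by reflection in the horizontal axis. Let $p_R(n)=\PP[W=n,\ R<\sR\le2R]$. Fourier inversion and Lemma~\ref{lem:cycle-fourier} give
\begin{equation}\label{eq:smooth}
p_R(n)\lesssim R^{-3/4-\alpha},\qquad|p_R(n+1)-p_R(n)|\lesssim R^{-3/4-2\alpha}.
\end{equation}
Summing the first bound over dyadic scales, we get
\begin{equation}\label{eq:atoms}
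\sup_n\PP[W=n,\ \sR>R]\lesssim R^{-3/4-\alpha}.
\end{equation}

\subsection{Convergence of averages}
\begin{lemma}\label{lem:average}
Let $\psi$ be a continuous function with compact support in $(0,\infty)$. Then $n^{3/8}\,\E\psi(\sA/n)$ and $n^{3/8}\,\E\psi(\sL/n^{5/8})$ converge as the real parameter $n$ tends to infinity.
\end{lemma}
\begin{proof}
Fix an integer $m\ge1$. Let $\Psi(l,a)$ be a bounded continuous function which vanishes unless $1/m\le a\le m$. We first show that
\begin{equation}\label{eq:joint}
n^{3/8}\,\E\Psi(\sL/n^{5/8},\sA/n)\quad\text{converges}.
\end{equation}

Call $i$ an \emph{up-step} if $Z^*_{i+1}=Z^*_i+1$. At an up-step the contour crosses an edge outside $\mc{T}$ and enters the cycle that this edge closes. It visits all four corners of each enclosed face. It then leaves at the first step $j>i$ with $Z^*_{j+1}=Z^*_i$, and $v_i,v_j$ are the endpoints of the edge. So the area and length of the cycle are
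\begin{equation}\label{eq:contour}
\sA_i=(j-i)/4,\qquad\sL_i=1+Z_i+Z_j-2\min_{[i,j]}Z.
\end{equation}

The orientation-preserving symmetries of $\Z^2$ act simply transitively on the corners, and the successor map is an equivariant bijection. Hence the configuration seen from $(v_k,f_k)$ has the same law for all $k$. Also, by reflection, the cycle closed by an edge is equally likely to lie on either side of it. Consequently
\[\mc{S}_n=n^{-5/8}\sum_{\text{up-steps }0\le i<n}\Psi(\sL_i/n^{5/8},\sA_i/n)\quad\text{satisfies}\quad\E\mc{S}_n=\frac{\lceil n\rceil}{2n^{5/8}}\,\E\Psi(\sL/n^{5/8},\sA/n).\]
It is enough to show that $\mc{S}_n$ converges in law and is uniformly integrable.

Put $u_k=\lceil kn/m\rceil$ for $0\le k\le m$. An up-step $i\in[u_{k-1},u_k)$ which contributes to $\mc{S}_n$ has $j\ge u_k$. The up-steps in this range with $j\ge u_k$ correspond bijectively to the unit intervals between $\min_{[u_{k-1},u_k]}Z^*$ and $Z^*_{u_k}$. For a level in such an interval, $i$ and $j$ are the steps nearest to time $u_k$, on either side, that cross this level. So $\mc{S}_n$ is a sum of $m$ integrals over the rescaled level, with bounded integrands.

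By Theorem~\ref{thm:HS} and Skorokhod's representation, along any sequence of $n$ we may assume that the rescaled processes converge locally uniformly. Only countably many levels are local minimum values of the limit of the second coordinate. At every other level in the interior of the limiting range, $i/n$ and $j/n$ converge, the latter possibly to infinity. By \eqref{eq:contour}, the integrand then converges to a function of the limiting process. Bounded convergence shows that $\mc{S}_n$ converges in law.

We turn to uniform integrability. Let $B\ge1$. By Lemma~\ref{lem:moments}, the cycles of diameter greater than $B\sqrt n$ contribute $O_\Psi(B^{-3/4})$ to $\mc{S}_n$ in $L^1$. Consider any other contributing up-step $i$. For each $k$ with $i<k\le i+4n/m$, the face $f_k$ lies inside its cycle. Hence the ray of $\mc{T}^*$ from $f_k$ uses the dual edge of step $i$ before reaching distance $\lceil2B\sqrt n\rceil$ from $f_k$. Let $M^{(k)}$ be the number of steps that this ray takes to reach that distance. Then the number of these up-steps is at most
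\[\frac mn\sum_{1\le k\le5n}M^{(k)}.\]
By stationarity and Theorem~\ref{thm:growth}(1), this has $L^2$ norm $O_{m,B}(n^{5/8})$. Thus $\mc{S}_n$ is uniformly integrable, and \eqref{eq:joint} follows.

The assertion for $\sA$ is a special case of \eqref{eq:joint}. For $\sL$, take $\Psi(l,a)=\psi(l)\chi(a)$, where $0\le\chi\le1$ is continuous, supported in $[1/m,m]$, and equal to $1$ on $[2/m,m/2]$. Suppose that $\psi$ vanishes below $\beta>0$. Put $R=m^{-1/4}\sqrt n$. By Lemma~\ref{lem:moments}, Markov's inequality, and \eqref{eq:atoms}, for large $n$ we have
\begin{align*}
\PP[\sA>mn/2]&\lesssim m^{-3/8}n^{-3/8},\\
\PP[\sL\ge\beta n^{5/8},\ \sR\le R]&\lesssim_\beta m^{-1/8}n^{-3/8},\\
\PP[\sA<2n/m,\ \sR>R]&\lesssim m^{-5/16}n^{-3/8}.
\end{align*}
So inserting $\chi$ changes $n^{3/8}\,\E\psi(\sL/n^{5/8})$ by $O_\psi(m^{-1/8})$. Letting $m\to\infty$ completes the proof.
\end{proof}

\subsection{From averages to point probabilities}
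\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Put $\tau=1+3/(4\alpha)$. This equals $8/5$ in the length case and $11/8$ in the area case. For $n\ge1$ we have
\[\sum_{n'\ge n}p_R(n')\lesssim R^{-3/4}(R^\alpha/n)^4,\]
by Lemma~\ref{lem:moments} and, in the area case, the bound $\sA\le4\sR^2$. By the Lipschitz bound in \eqref{eq:smooth}, the same sum is $\gtrsim p_R(n)^2R^{3/4+2\alpha}$. Combining these two estimates with the first bound in \eqref{eq:smooth}, we obtain
\begin{equation}\label{eq:scales}
n^\tau p_R(n)\lesssim\min\big((R^\alpha/n)^{-\tau},(R^\alpha/n)^{2-\tau}\big).
\end{equation}

For large $n$, the probability $\PP[W=n]$ is the sum of $p_R(n)$ over $R=1,2,4,\ldots$. So \eqref{eq:scales} shows that $g(n)=n^\tau\PP[W=n]$ is bounded. Let $0<\beta<1$ and $n\le n'\le(1+\beta)n$. Use \eqref{eq:scales} for the scales with $R^\alpha\le\beta^{1/4}n$, and the Lipschitz bound for the others. This gives
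\[n^\tau\big|\PP[W=n']-\PP[W=n]\big|\lesssim\beta^{(2-\tau)/4}+\beta^{1-(1+\tau)/4}\lesssim\beta^{1/10}.\]
Let $\psi\ge0$ be continuous, supported in $[1,1+\beta]$, and of integral $1$. As $n\to\infty$ with $\psi$ fixed,
\[n^{\tau-1}\,\E\psi(W/n)=g(n)+O(\beta^{1/10})+o(1).\]
The left side converges by Lemma~\ref{lem:average}. Since $\beta$ is arbitrary, $g(n)$ converges. This proves both asymptotic formulas with constants $c_1,c_2\ge0$.

It remains to show that the constants are positive. Let each face send unit mass to each edge that its ray in $\mc{T}^*$ uses until it reaches distance $R$. An edge receives mass only from faces which are within distance $R+1$ of it and are enclosed by the corresponding cycle. By translation invariance and Theorem~\ref{thm:growth}(1),
\[R^{5/4}\lesssim\E M_R\lesssim\E\min(\sA,R^2).\]
If $c_2=0$, the right side would be $o(R^{5/4})$. Hence $c_2>0$, and so $\PP[\sR>R]\ge\PP[\sA>4R^2]\gtrsim R^{-3/4}$. On the other hand, \eqref{eq:atoms} gives $\PP[\sL\le\beta R^{5/4},\ \sR>R]\lesssim\beta R^{-3/4}$. For a small fixed $\beta$ we conclude that $\PP[\sL>\beta R^{5/4}]\gtrsim R^{-3/4}$. This forces $c_1>0$.
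\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erased}]
Let $\mc{C}$ be a lattice cycle of length $n\ge4$, with a vertex $z$ and an edge $e$. Consider the event that $\mc{T}$ contains all edges of $\mc{C}$ other than $e$, and that $z$ is the vertex of $\mc{C}$ nearest to the end of $\mc{T}$. Its probability $\mu(\mc{C},z)$ does not depend on $e$. Indeed, in a large box with wired boundary, exchanging one edge of $\mc{C}$ for another is a bijection between the corresponding sets of spanning trees.

For every pair $(\mc{C},z)$, send mass $\mu(\mc{C},z)$ from each edge of $\mc{C}$ to each of the two edges of $\mc{C}$ at $z$. The edge $\{0,\e\}$ sends total mass $2\,\PP[\sL=n]$ and receives total mass $2n\,\PP[\hat\gamma(n-1)=\e]$. These are equal by invariance under the symmetries of the lattice. Thus $\PP[\hat\gamma(n-1)=\e]=\PP[\sL=n]/n$, and the result follows from Theorem~\ref{thm:cycle}.
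\end{proof}

\end{document}
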